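\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hw}{\hat w}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ca}{\mathrm{cap}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\wrk}{\mathrm{wr}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\proc}[1]{\textsc{#1}}

\title{From Polylogarithmic to Doubly Logarithmic:\\
The Optimal Update Time for\\ Dynamic Submodular Maximization over Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider maximizing a monotone submodular function under a matroid constraint while elements of an $n$-element ground set are inserted and deleted. Update time is the number of value and independence queries. For the ratio $4+\epsilon$, a sequence of papers reduced it from quadratic in the rank (D\"utting et al.), to linear in the rank, and recently to $\poly(\log n)$ (Banihashem et al.). Whether it can be reduced further, and whether it must grow with $n$ at all, remained open.

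We show that the optimal update time is $\Theta(\log\log n)$. For every fixed $\epsilon>0$ we give an algorithm that always holds a $(4+\epsilon)$-approximate solution and makes $O(\log\log n)$ expected amortized queries per update against an oblivious adversary. Conversely, every randomized algorithm with any constant approximation ratio needs $\Omega(\log\log n)$ amortized independence queries, even for a linear objective and a partition matroid.
\end{abstract}

\section{Introduction}

A service that displays a few items from a large catalogue wants a selection that is valuable, not redundant, and within its quotas. Monotone submodular functions model the first two requirements and matroids model the third. Since the catalogue keeps changing, the selection has to be maintained rather than recomputed.

In the \emph{fully dynamic} problem we have oracle access to a monotone submodular function $f$ and to a matroid of rank $k$, both on a ground set of size $n$. Each update inserts or deletes an element. After each update the algorithm must hold an independent set of active elements whose value approximates $\OPT$, the best value of such a set.

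D\"utting et al.~\cite{DFLNZ} obtained a $(4+\epsilon)$-approximation with $\tilde O(k^2)$ queries per update, and Banihashem et al.~\cite{SODA} obtained one with $\tilde O(k)$. Most recently, Banihashem, Goudarzi, Hajiaghayi, Jabbarzade and Monemizadeh~\cite{BGHJM} reached $\poly(\log n,1/\epsilon)$. The lower bounds of Chen and Peng~\cite{CP} apply only to ratios below $2$, so they do not say where this progression ends. We determine the end point.

\paragraph{Overview of Our Algorithm.}
We keep nested sets of selected elements, one per \emph{layer}. Layer $s$ has a rate $\rho_s$, and the rates grow geometrically. An element offered to layer $s$ is selected with probability about $\rho_s$ divided by its marginal gain. It therefore contributes expected weight about $\rho_s$, which we call one \emph{unit}. In earlier layered algorithms an update may do work in every layer. We offer an element only to the last layer where it is still useful, and we find that layer by binary search among $O(\log n)$ candidates. The next layer certifies that the element can be ignored.

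A layer is reset when its losses reach a small fraction of its weight. A unit of change in one layer is only a small fraction of a unit in the layers above it. So resets that are caused by lower layers form a convergent series, and the remaining resets can be charged to deletions. Three difficulties arise.

First, a reset destroys the certificates of the layer below. Offering those elements again one layer higher could move them through all the layers. We repair them in place with a slightly larger threshold, and we show that this margin bounds the weight of any repair by the weight that was lost.

Second, independent coin tosses are too variable for elements of large marginal gain. These elements wait in lists until there are enough of them to sample from. A waiting element may have to move, and we show that such moves cost $O(\log\log n)$ queries per unit in total.

Third, locating an exchange in an independent set by binary search takes $\Theta(\log k)$ queries. We locate exchanges only approximately, and in groups.

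\begin{theorem}\label{thm:upper}
For every $\epsilon\in(0,1)$ there is a randomized fully dynamic algorithm for monotone submodular maximization under a matroid constraint that, after every update, holds a solution of value at least $\OPT/(4+\epsilon)$. Against an oblivious adversary, its expected amortized update time is $2^{\poly(1/\epsilon)}\cdot\log\log n$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Fix $\alpha\ge1$ and let $n$ be sufficiently large. Every randomized algorithm that maintains an expected $\alpha$-approximation against an oblivious adversary makes $\Omega(\alpha^{-1}\log\log n)$ expected amortized independence queries. This holds even if $f$ is a known linear function and the matroid is a partition matroid.
\end{theorem}

Thus the update time is $\Theta(\log\log n)$ for every constant ratio above $4$. Compared with~\cite{BGHJM}, the dependence on $n$ is exponentially smaller, and the approximation holds always rather than in expectation. The ratio is the same, and our dependence on $\epsilon$ is worse. As in the papers above, we count only oracle queries.

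\subsection{Related Work}

Dynamic submodular maximization began with cardinality constraints~\cite{LMNTZ,Mon}, where the ratio $2+\epsilon$ is attainable in polylogarithmic time~\cite{LMNTZ,ICML} and smaller ratios are not~\cite{CP}. For matroids, the ratio $4$ comes from the streaming algorithm of Chakrabarti and Kale~\cite{CK}. A better streaming ratio is known~\cite{FLNSZ} and is nearly optimal in that model~\cite{HMM}. D\"utting et al.~\cite{Cons} study the number of changes to the solution instead of the number of queries. For linear objectives, an exactly optimal base can be maintained with $O(\log n)$ rank queries per update~\cite{dVG}.

We use several known ideas. The acceptance rule and the argument for the ratio $4$ follow~\cite{CK}, with marginal gains taken against all selected elements as in~\cite{SODA,BGHJM}. Sampling inversely to the marginal gain is due to Zhang, Tatti and Gionis~\cite{ZTG}, and our online use of it resembles Meyerson's facility location rule~\cite{Mey}. Layers indexed by density appear in dynamic set cover~\cite{GKKP}. Charging a random choice to deletions from its sample space is standard in dynamic matching~\cite{BGS,Sol}. Our lower bound uses a tree of time scales, as in~\cite{PD}, and a martingale argument similar to one in~\cite{Dru}.

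\subsection{Preliminaries}

\paragraph{Submodular functions and matroids.}
We write $f(A\mid B)=f(A\cup B)-f(B)$. Subtracting $f(\emptyset)$ can only make approximation harder, so we assume $f(\emptyset)=0$. The algorithm ignores loops and elements of value zero, which costs two queries per insertion.

\paragraph{Model.}
The active set is initially empty, and the update sequence is fixed in advance. A query may involve any element inserted so far, including deleted ones. The expected amortized update time is at most $q$ if every sequence of $U$ updates causes at most $qU$ queries in expectation. The algorithm knows $n$. By padding, we may assume that $n$ exceeds any fixed polynomial in $1/\epsilon$.

\paragraph{Picks.}
Let $\eta\le1/100$ be a sufficiently small constant multiple of $\epsilon$. A \emph{pick} $p$ is a record consisting of an element and a weight $w(p)>0$. Let $\hw(p)$ be $w(p)$ rounded down to a power of $1+\eta$. Both weights extend additively to sets. In $f$ and in the matroid, a pick stands for its element, and two picks of one element are parallel. For a set $K$ of picks, let $K_{\ge x}=\{p\in K:\hw(p)\ge x\}$, and put
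\[
\beta_K(e)=\max\{x>0: e\in\mathrm{span}(K_{\ge x})\},\qquad
\wrk(K)=\int_0^\infty\rank(K_{\ge x})\,dx .
\]
Here $\beta_K(e)=0$ if no such $x$ exists. The weighted rank $\wrk(K)$ is the largest $\hw$-weight of an independent subset of $K$, and it is monotone and submodular. We say that $K$ \emph{$(a,\tau)$-settles} $e$ if
\[
f(e\mid K)\le a\max\{\beta_K(e),\tau\}.
\]
This property is preserved when picks are added to $K$.

\section{Algorithms}

We use the parameters
\[
a_i=2+i\eta,\quad \xi=\eta/6,\quad R=8/\eta,\quad \delta=\eta^3/200,\quad
\rho_s=R^s,\quad \tau_s=\delta\rho_s\qquad(s\in\mathbb Z).
\]
Section~\ref{sec:del} fixes $\lambda=\poly(\eta)\le1/3$ and $L=\poly(1/\eta)\log n$. We put $J=\lceil2/\lambda\rceil$ and $d=\lceil\log_2L\rceil$.

After every $n$ updates we discard the data structure and reinsert the active elements. It therefore suffices to describe one \emph{phase}, which has $T\le2n$ insertions. Each insertion creates a new copy of its element, and a pick refers to one copy.

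\paragraph{Layered Dynamic Structure:}
Each layer $s\in\mathbb Z$ has a set $K_s$ of picks, initially empty. These sets change in two ways.
\begin{itemize}
\item To \emph{append} $e$ at layer $s$, we create a new pick of $e$ with weight $f(e\mid K_s)$ and add it to $K_h$ for all $h\ge s$.
\item A \emph{reset} of layer $s$ replaces $K_s$ by $K_{s-1}$.
\end{itemize}
Hence $K_{s-1}\subseteq K_s$ always holds, and a pick that leaves $K_s$ never returns to it. An \emph{epoch} of a layer is a period between its resets. The \emph{own} picks of layer $s$ are those appended at $s$ in its current epoch, and $\mu_s$ is their total weight.

Every active element is in the \emph{queue}, or \emph{waits} in a list $(s,c)$, or is a \emph{guest} or a \emph{resident} of some layer. To \emph{enroll} an element at $s$ means to make it a guest of layer $s$. Guests of layer $s$ will be settled by $K_{s+1}$, and residents by $K_s$.

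The quantity $\loss_s$ is the sum of three terms, all counted within the current epoch of layer $s$:
\begin{itemize}
\item the \emph{drift}, which is the weight that has entered $K_{s-1}$ plus the weight that has left it;
\item the weight of the own picks whose elements have been deleted;
\item the \emph{allowance}, which is $\tau_{s+1}$ times the number of enrollments at $s$.
\end{itemize}
Define
\[
\ca_s=\min\{n\rho_s,\ w(K_{s+1})/L^2\},\qquad
\varphi_s=\begin{cases}L\cdot\ca_s&\text{if }\ca_s>\rho_s/2,\\0&\text{otherwise.}\end{cases}
\]
Layer $s$ is \emph{due} if $\loss_s>\eta(\mu_s+\varphi_s)$.

All sufficiently low layers are empty. All sufficiently high layers have $\mu_s=\varphi_s=0$, so they are due whenever the set below them changes and they merely copy it. We do not store these layers, and we perform their resets in one step without queries.

\paragraph{Inspection:}
For each $s$ and each power $x\ge\tau_s$ of $1+\eta$, we store a basis of $(K_s)_{\ge x}$. A reset copies these bases from the layer below. Appending a pick updates each affected basis with one query. For $\tau\ge\tau_s$, we can then test with $O(1)$ queries whether $K_s$ $(a,\tau)$-settles $e$.

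We call $e$ \emph{$a$-open at $s$} if $f(e\mid K_s)>\max\{\rho_s,\,a\beta_{K_s}(e)\}$. This can also be tested with $O(1)$ queries. Since the sets are nested, an element that is $a$-open at $s$ is $a$-open at every lower layer.

\paragraph{Placement (\proc{Place}$(e,s)$):}
This procedure is called only when
\begin{equation}\label{eq:pre}
e\text{ is $a_1$-open at }s\qquad\text{and}\qquad e\text{ is not $a_2$-open at }s+1 .
\end{equation}
\begin{enumerate}
\item If $K_{s+1}$ does not $(a_2,\tau_{s+1})$-settle $e$, append $e$ at layer $s+1$, make it a resident of that layer, and stop. We call this a \emph{sure} pick.
\item Let $w=f(e\mid K_s)$. If $w\le\ca_s$, enroll $e$ at $s$, append it at $s$ with probability $\rho_s/w$, and stop. We call this a \emph{toss}.
\item Otherwise add $e$ to the list $(s,c)$ with $2^c\le w<2^{c+1}$. If this list now has $q_{s,c}=\lceil2^c/\rho_s\rceil$ members, append a uniformly random member at $s$, enroll all members at $s$, and empty the list. We call these members a \emph{packet}.
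\end{enumerate}
Since $w>\rho_s$, every list in use has $2^c>\rho_s/2$, and therefore $q_{s,c}\le2\cdot2^c/\rho_s$.

\paragraph{Search (\proc{Search}$(e)$):}
Use binary search to find the largest $s$ at which $e$ is $a_2$-open. Record it as $s_0(e)$ and call \proc{Place}$(e,s)$.

\paragraph{Waiting Lists (\proc{Refresh}$(e)$):}
Three rules apply at all times to an element $e$ that waits in $(s,c)$.
\begin{itemize}
\item[(W1)] It becomes \emph{marked} once the picks appended at layers $\le s$ since its last \emph{test} weigh more than $\xi2^c$. Entering a list counts as a test, and so does being unmarked. A marked element stays in its list.
\item[(W2)] It moves to the queue if $\ca_s>2^{c+2}$.
\item[(W3)] It moves to the queue if a reset of a layer $\ell\le s+1$ removes weight at least $2^{\ell-s-2}\,\xi2^c$ from $K_\ell$.
\end{itemize}
For a marked element $e$ in $(s,c)$, the procedure \proc{Refresh}$(e)$ does the following.
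\begin{enumerate}
\item If $f(e\mid K_s)\ge2^{c-1}$ and $f(e\mid K_s)>a_1\beta_{K_s}(e)$, unmark $e$ and stop.
\item Otherwise remove $e$ from its list and inspect the layers $s,s-1,\dots,s_0(e)-d$ in turn. At the first layer $s'$ where $e$ is $a_1$-open, call \proc{Place}$(e,s')$ and stop. If there is no such layer, move $e$ to the queue.
\end{enumerate}

\paragraph{Layer Reconstruction (\proc{Reset}$(s)$ and \proc{Repair}$(\ell)$):}
\proc{Reset}$(s)$ first calls \proc{Repair}$(s-1)$. It then moves all guests and residents of layer $s$ to the queue, sets $K_s\gets K_{s-1}$, and begins a new epoch.

In \proc{Repair}$(\ell)$, let $G$ be the set of guests of layer $\ell$, and let $H=12\,w(K_{\ell+1}\setminus K_\ell)/\eta$.
\begin{enumerate}
\item If $|G|\le\lambda H/\rho_\ell$, move all of $G$ to the queue and stop.
\item Run a \emph{trial} on a scratch copy $K$ of $K_\ell$. Call $e\in G$ \emph{unsettled} if $K$ does not $(a_4,\tau_{\ell+1})$-settle it. Let $t_i=2^i\rho_\ell$, and draw $j$ uniformly from $\{1,\dots,J\}$. For $i=1,\dots,j$, make one pass over $G$. If $e$ is unsettled when it is visited, add to $K$ a pick of $e$ of weight $f(e\mid K)$, with probability $\min\{1,t_i/f(e\mid K)\}$.
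\item If more than $\lambda H/t_j$ elements are unsettled at the end, discard the trial and repeat step~2. Otherwise append the picks of the trial at layer $\ell$, in the same order. Move the unsettled elements to the queue, and make the rest of $G$ residents of layer $\ell$.
\end{enumerate}

\paragraph{Main Algorithm:}
An inserted element joins the queue. A deleted element is removed from its list or layer, but its picks remain. We then repeat the first applicable step below until none applies.
\begin{enumerate}
\item \proc{Reset} the lowest layer that is due.
\item \proc{Refresh} a marked element of the lexicographically smallest list $(s,c)$ that contains one.
\item Remove an element from the queue and \proc{Search} for it.
\end{enumerate}

Call a pick \emph{good} if it is an own pick of some layer $j$, its element has not been deleted, and it was created before the current epoch of every layer above $j$ began. Let $Y$ be the set of good picks at the end of the update. The output is the independent subset of $Y$ provided by the following lemma, which is proved in Appendix~\ref{app}.

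\begin{lemma}\label{lem:output}
Let $Y$ be a changing set of at most $n$ picks in which the picks of any one rounded weight are independent. Suppose $L\ge(1+\log_{1+\eta}(n/\eta^2))/\eta$. There is a deterministic algorithm that maintains an independent set $I\subseteq Y$ with $\hw(I)\ge\wrk(Y)-8\eta\,\hw(Y)$, using $O(\eta^{-2}\log L)$ amortized queries per change of $Y$.
\end{lemma}

\section{Analysis}

The notation $O_\eta(\cdot)$ hides factors of at most $2^{\poly(1/\eta)}$. A pick appended at layer $s$ has $w(p)/\rho_s$ \emph{units}.

\subsection{Deterministic Properties of the Data Structure}

We first show that the weight of a set of picks bounds its effect on marginal gains.

\begin{lemma}\label{lem:closed}
Let $K$ be the value of some $K_s$ at some time, and let $K'$ be any set of picks. Then $f(K\mid K')\le w(K\setminus K')$. Consequently, $f(e\mid K')\le f(e\mid K)+w(K\setminus K')$ for every $e$.
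\end{lemma}
\begin{proof}
The \emph{context} of a pick appended at $j$ is the set $K_j$ just before its creation. Every $K_s$ contains the context of each of its picks, since both appending and resetting preserve this property. Add the picks of $K\setminus K'$ to $K'$ in order of creation. Each is added after its whole context, so it gains at most its weight. The second claim follows from $f(e\mid K')\le f(K\mid K')+f(e\mid K\cup K')$.
\end{proof}

The next lemma says that a small amount of growth cannot use up a margin of $\eta$.

\begin{lemma}\label{lem:margin}
Let $2\le a'\le a-\eta$ and $a\le3$. Suppose $f(e\mid K_h)>a\beta_{K_h}(e)$ at the start of a period that is divided into intervals. Let $u_i$ be $f(e\mid K_h)$ at the start of the $i$th interval. Suppose that the picks appended at layers $\le h$ during this interval weigh at most $y_iu_i$, where $\sum_iy_i\le2\xi$. Then at the end of the period, $u=f(e\mid K_h)$ satisfies $u\ge(1-2\xi)u_1$ and $u>a'\beta_{K_h}(e)$.
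\end{lemma}
\begin{proof}
By Lemma~\ref{lem:closed}, the marginal gain at the end of interval $i$ is at least $(1-y_i)u_i$. So $u\ge(1-2\xi)u_i$ for all $i$, and every new pick weighs less than $u/4$. Thus the final value of $\beta_{K_h}(e)$ is at most $\max\{\beta,u/4\}$, where $\beta$ is its initial value. Finally, $a'u/4<u$ and $a'\beta<(a'/a)u_1\le(1-2\xi)u_1\le u$.
\end{proof}

Rule (W3) keeps the certificate of a waiting element valid.

\begin{lemma}\label{lem:wait}
If $e$ waits in $(s,c)$, then $f(e\mid K_s)\le3\cdot2^c$, and one of the following holds.
\begin{itemize}
\item[(A)] $w(K_{s+1}\setminus K_s)\ge\xi2^c$, and $K_{s+1}$ $(a_2,\tau_{s+1})$-settles $e$.
\item[(B)] $\beta_{K_{s+1}}(e)\ge2^c/3$, and $f(e\mid K_{s+1})\le a_3\beta_{K_{s+1}}(e)$.
\end{itemize}
In both cases $w(K_{s+1})\ge\xi2^c$.
\end{lemma}
\begin{proof}
At the time $e$ entered the list, let $K=K_{s+1}$ and $\Gamma_\ell=K_\ell\setminus K_{\ell-1}$ for $\ell\le s+1$. The set $\Gamma_\ell$ stays in $K_\ell$ until the next reset of layer $\ell$, which removes all of it. If that reset has happened, then $w(\Gamma_\ell)<2^{\ell-s-2}\xi2^c$ by (W3). Summing over $\ell$, each of $K_s$ and $K_{s+1}$ has lost less than $\xi2^c$ of the weight it held at entry. Lemma~\ref{lem:closed} now gives $f(e\mid K_s)\le2^{c+1}+\xi2^c$.

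By step 1 of \proc{Place}, the set $K$ $(a_2,\tau_{s+1})$-settles $e$. If $w(\Gamma_{s+1})\ge\xi2^c$, then layer $s+1$ has not been reset since entry, and (A) holds.

Otherwise Lemma~\ref{lem:closed} gives $f(e\mid K)\ge(1-\xi)2^c>a_2\tau_{s+1}$. So $\beta=\beta_K(e)$ satisfies $f(e\mid K)\le a_2\beta$ and $\beta\ge2^c/3$. No pick of $K$ of weight at least $\beta$ has left $K_{s+1}$, so $\beta_{K_{s+1}}(e)\ge\beta$. Moreover, $f(e\mid K_{s+1})\le a_2\beta+\xi2^c\le a_3\beta$. This is (B).
\end{proof}

The following lemma is the reason that repairs do not cascade. After weight $\Delta$ is removed, a slightly more demanding rule can select only $O(\Delta/\eta)$ new weight, in whatever order it proceeds.

\begin{lemma}\label{lem:hyst}
Suppose $K_{\ell+1}$ $(a_3,\tau_{\ell+1})$-settles every guest of layer $\ell$. Then in any trial of \proc{Repair}$(\ell)$, even one continued for all $J$ passes, the new picks weigh at most $H$.
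\end{lemma}
\begin{proof}
Write $K^+=K_{\ell+1}$, $\Delta=w(K^+\setminus K_\ell)$ and $\tau=\tau_{\ell+1}$. Let $p_1,p_2,\dots$ be the new picks, and let $W$ be their total weight. Let $K^i=K_\ell\cup\{p_1,\dots,p_{i-1}\}$, and define
\[
\theta_i=\max\{\beta_{K^i}(p_i),\tau\},\qquad
y_i=\min\bigl\{\max\{\beta_{K^+}(p_i),\tau\},\ \hw(p_i)\bigr\}.
\]
The selection rule gives $\theta_i<w(p_i)/a_4$. The gain $f(p_i\mid K^+\cup K^i)$ is at most $a_3\max\{\beta_{K^+}(p_i),\tau\}$, and it is also at most $w(p_i)\le a_3\hw(p_i)$. Hence, by Lemma~\ref{lem:closed},
\[
W=f(\{p_1,p_2,\dots\}\mid K_\ell)\le f(K^+\mid K_\ell)+\sum_if(p_i\mid K^+\cup K^i)\le\Delta+a_3\sum_iy_i .
\]
Fix $x>0$ and consider the picks $p_i$ with $\theta_i<x\le y_i$. Each of them is spanned by $K^+_{\ge x}$, has $\hw(p_i)\ge x$, and is not spanned by $K^i_{\ge x}$. So they are independent after contracting $(K_\ell)_{\ge x}$, and their number is at most $|(K^+\setminus K_\ell)_{\ge x}|$. Integrating over $x$ gives $\sum_i(y_i-\theta_i)\le\Delta$. Therefore $W\le(1+a_3)\Delta+(a_3/a_4)W$, which yields $W\le12\Delta/\eta=H$.
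\end{proof}

We now collect the invariants of the data structure.

\begin{lemma}\label{lem:inv}
The following hold throughout the execution.
\begin{enumerate}
\item[(i)] Every call of \proc{Place} satisfies \eqref{eq:pre}. A list $(s,c)$ never has more than $q_{s,c}$ members, and no member of a packet is marked.
\item[(ii)] Every guest of layer $s$ is $(a_3,\tau_{s+1})$-settled by $K_{s+1}$. Every resident of layer $s$ either has its sure pick in $K_s$, or was enrolled at $s$ in the current epoch and is $(a_4,\tau_{s+1})$-settled by $K_s$.
\item[(iii)] A pick $p$ appended at layer $s$ satisfies $2\max\{\beta_{K_s}(p),\tau_s\}<w(p)\le n\rho_s/\lambda$ when it is created. A sure pick has at most one unit. The pick of a packet of size $q$ has between $q/5$ and $3q$ units. A call of \proc{Repair} appends at most $|G|/\lambda$ units.
\item[(iv)] \proc{Search} finds its layer with $O(\log\log n)$ queries.
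\end{enumerate}
\end{lemma}
\begin{proof}
(i) Condition \eqref{eq:pre} is immediate for \proc{Search}, and for \proc{Refresh} when $s'<s$. If $s'=s$, then step 1 of \proc{Refresh} failed because $f(e\mid K_s)<2^{c-1}$. In case (A) of Lemma~\ref{lem:wait}, $e$ is not $a_2$-open at $s+1$. The same is true in case (B), since $f(e\mid K_{s+1})<2^{c-1}\le2\beta_{K_{s+1}}(e)$.

This also shows that \proc{Refresh} can move an element only to a lexicographically smaller list. By the order of the steps in the main algorithm, no element ever enters a list that has a marked member. A list is emptied as soon as it is full.

(ii) A new guest is settled by step 1 of \proc{Place} or by Lemma~\ref{lem:wait}. The set $K_{s+1}$ only grows until layer $s+1$ is reset, and \proc{Repair}$(s)$ then leaves no guests at $s$. New residents have the stated property by construction, and $K_s$ only grows while they are residents.

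(iii) For sure picks and tosses, the claims follow from \eqref{eq:pre} and the rules of \proc{Place}. For \proc{Repair}, they follow from its selection rule, Lemma~\ref{lem:hyst}, and $H<|G|\rho_\ell/\lambda$.

At its last test, a member $e$ of a packet had $f(e\mid K_s)\ge2^{c-1}$ and $f(e\mid K_s)>a_1\beta_{K_s}(e)$. It is unmarked, so Lemma~\ref{lem:margin} applies with a single interval. Together with Lemma~\ref{lem:wait}, this gives $f(e\mid K_s)>2\beta_{K_s}(e)$ and $0.49\cdot2^c\le f(e\mid K_s)\le3\cdot2^c$. The claims follow because $2^c/\rho_s\le q\le\min\{n,\,2\cdot2^c/\rho_s\}$.

(iv) The own picks of a layer have distinct elements, so $\mu_j\le n^2\rho_j/\lambda$. Consider a pick of $K_s$ that is no longer an own pick. It lies in $K_h\setminus K_{h-1}$ for some $h\le s$ above the layer where it was appended. It left $K_{h-1}$ during the current epoch of $h$, so it is counted in the drift of $h$. No layer is due when \proc{Search} runs, and hence
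\[
w(K_s)\le\sum_{j\le s}(2\mu_j+\varphi_j)\le n^3\rho_s .
\]
If $5n^3\rho_s\le f(e)$, then $f(e\mid K_s)\ge4f(e)/5$ and $\beta_{K_s}(e)\le f(e)/5$, so $e$ is $a_2$-open at $s$. If $\rho_s\ge f(e)$, it is not. Only $O(\log n)$ layers lie in between.
\end{proof}

\subsection{Approximation}

\begin{theorem}\label{thm:approx}
After every update, the output has value at least $\OPT/(4+O(\eta))$.
\end{theorem}
\begin{proof}
Let $X=\bigcup_sK_s$ and $M=w(X)$. We have $\varphi_s\le\min\{nL\rho_s,M/L\}$, and $\varphi_s=0$ when $\rho_s\ge2M/L^2$. So $\sum_s\varphi_s\le O(\log n)\cdot M/L\le M$ for our choice of $L$. No layer is due, and therefore
\[
\sum_s\loss_s\le\eta\sum_s(\mu_s+\varphi_s)\le2\eta M .
\]
Every pick in $X\setminus Y$ is counted in some $\loss_s$. A pick that is no longer an own pick is counted in a drift, as in Lemma~\ref{lem:inv}(iv). So is a pick created during the current epoch of a higher layer. The remaining ones are own picks of deleted elements. Thus $w(X\setminus Y)\le2\eta M$.

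List the good picks in order of creation. By the definition of goodness, their layers are nondecreasing, so each has all earlier good picks in its context. This has three consequences.
\begin{itemize}
\item By submodularity, $f(I)\ge w(I)$ for every $I\subseteq Y$.
\item By Lemma~\ref{lem:inv}(iii), $Y$ has distinct elements, and its picks of equal rounded weight are independent. So Lemma~\ref{lem:output} applies.
\item Each good pick $p$ increases the weighted rank of the earlier ones by at least $\hw(p)-w(p)/2\ge(\frac12-\eta)w(p)$. Hence $M\le(2+O(\eta))\wrk(Y)$.
\end{itemize}

The queue is empty. By Lemmas~\ref{lem:wait} and~\ref{lem:inv}(ii), every active element satisfies $f(e\mid X)\le a_4\beta_X(e)+3r(e)$. Here $r(e)=\tau_{s+1}$ if $e$ is a guest of layer $s$, is a resident of $s$ made by \proc{Repair}, or waits at $s$ in case (A); otherwise $r(e)=0$. The guests and residents contribute at most the sum of the allowances, which is at most $2\eta M$. The elements that wait at $s$ in case (A) belong to lists with $2^c\le w(K_{s+1}\setminus K_s)/\xi$. They contribute at most
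\[
\frac{4\,w(K_{s+1}\setminus K_s)}{\xi\rho_s}\,\tau_{s+1}\le\eta\,w(K_{s+1}\setminus K_s).
\]
Summing over $s$ gives $\sum_er(e)\le3\eta M$.

Let $O$ be an optimal solution. At most $\rank(X_{\ge x})$ of its elements have $\beta_X(o)\ge x$, so $\sum_{o\in O}\beta_X(o)\le\wrk(X)\le\wrk(Y)+2\eta M$. Since $f(X)\le M$ by Lemma~\ref{lem:closed},
\[
\OPT\le f(X)+\sum_{o\in O}f(o\mid X)\le M+a_4\bigl(\wrk(Y)+2\eta M\bigr)+9\eta M\le(4+O(\eta))\wrk(Y).
\]
The output has value at least $\wrk(Y)-8\eta M\ge(1-O(\eta))\wrk(Y)$.
\end{proof}

\subsection{Randomized Properties of the Data Structure}

Fix a phase. Number its $T$ inserted copies in the order of their deletion, putting those that are never deleted last. This \emph{deletion order} is fixed in advance because the adversary is oblivious.

To keep all expectations finite, we halt the algorithm after $N$ calls of \proc{Place} or at the end of the phase, whichever comes first. We then imagine that all remaining elements are deleted in order, with no reaction from the algorithm. Our bounds will not depend on $N$, so they hold for the actual algorithm by monotone convergence.

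They also imply termination with probability one, because only finitely many steps occur between two calls of \proc{Place}. Indeed, \proc{Repair} appends only guests, and only \proc{Place} creates guests. Once appending stops, no new marks appear, and a layer that has been reset can be due again only if the set below it changes. Induction from the lowest layer then bounds the number of resets.

Let $\cA$ be the total number of units appended, and let $\cE$ be the number of enrollments. Both are bounded in terms of $N$. A toss yields one unit in expectation, and a packet of size $q$ yields at least $q/5$ units. Hence
\begin{equation}\label{eq:enrol}
\E\cE\le5\,\E\cA .
\end{equation}
Let $W_s$ be the total weight appended at layers $\le s$. Exactly this much weight enters $K_s$, and at most this much leaves it. Summing a geometric series gives
\begin{equation}\label{eq:geo}
\sum_sW_s/\rho_s\le2\cA .
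\end{equation}
A pick \emph{dies} if its element is deleted before the end of the epoch, of its own layer, in which it was appended. Let $\cD$ be the total number of units of the picks that die. An enrollment is \emph{lost} if its element is deleted before the end of the epoch in which it was made. By \eqref{eq:geo}, the drifts contribute at most $\sum_s2W_{s-1}/\rho_s\le4\cA/R=\eta\cA/2$ to the following sum, which is taken over all epochs of all layers:
\begin{equation}\label{eq:loss}
\sum_{\text{epochs}}\loss_s/\rho_s\le\eta\cA/2+\cD+\delta R\,\cE .
\end{equation}

We bound the units that die separately for each kind of pick, starting with \proc{Repair}.

\begin{lemma}\label{lem:repair}
Each trial of \proc{Repair}$(\ell)$ is accepted with probability at least $1/2$. For every $\kappa'>0$, the expected number of units of one call that die is at most
\[
2^{J+2}\kappa'|G|+\frac{4\lambda H}{\rho_\ell}+\frac{\E Z}{\lambda\kappa'},
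\]
where $Z$ counts the residents made by this call that are deleted while they are still residents.
\end{lemma}
\begin{proof}
Imagine that the trial runs for all $J$ passes, and let $N_i$ be the number of unsettled elements after pass $i$. Each of them was unsettled when visited in pass $i$, and had marginal gain above $t_i$ at that time. Every visit of this kind adds expected weight $t_i$. By Lemma~\ref{lem:hyst}, $\sum_i\E[t_iN_i]\le H$. Thus $\E[t_jN_j]\le H/J$, and by Markov's inequality the trial is discarded with probability at most $1/(\lambda J)\le1/2$. (If $H=0$, it is never discarded.)

Given $j$, call the first $\lfloor\kappa'|G|+\lambda H/t_j\rfloor$ elements of $G$ in the deletion order \emph{early}. In one trial, each element contributes expected weight at most $\sum_{i\le j}t_i\le2t_j$. So the early picks have expected weight at most $2^{J+1}\kappa'|G|\rho_\ell+2\lambda H$. Conditioning on acceptance at most doubles this.

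If any other pick of the call dies, then more than $\kappa'|G|+\lambda H/t_j$ elements of $G$ are deleted in the current epoch of layer $\ell$. At most $\lambda H/t_j$ of them were sent to the queue, so $Z\ge\kappa'|G|$. In this case the whole call has at most $|G|/\lambda\le Z/(\lambda\kappa')$ units.
\end{proof}

Tosses need more care, because the set of elements that are tossed depends on the outcomes of earlier tosses.

\begin{lemma}\label{lem:toss}
The expected number of units from tosses that die is at most twice the expected number of lost enrollments made by tosses, plus $200\ln(2n+1)\,\E\cA/(\eta L)$.
\end{lemma}
\begin{proof}
Divide the tosses at layer $s$ into \emph{stages}. A stage begins with the first toss that is not in an earlier stage. Let $C>\rho_s$ be the value of $\ca_s$ at that toss. The stage ends when $\ca_s$ leaves $[C/2,2C]$ or layer $s$ is reset.

Let $X_i\in[0,2C]$ be the weight appended by the $i$th toss of the stage. Its conditional mean is $\rho_s$. For $r\in\{0,\dots,T\}$, let $Y_r=\sum_i(X_i-2\rho_s)/(2C)$, where the sum is over the tosses of the first $r$ elements in the deletion order. Since $e^x\le1+2x$ on $[0,1]$, each $e^{Y_r}$ evolves as a supermartingale. Conditioned on the history before the stage, Jensen's inequality gives
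\[
\E\max_rY_r\le\ln\sum_r\E e^{Y_r}\le\ln(2n+1).
\]
Now let $r$ be the number of deletions before the epoch ends. The units of the stage that die are at most twice its lost enrollments, plus $(2C/\rho_s)\max_rY_r$.

It remains to bound $\sum C/\rho_s$ over all stages. There are three kinds.
\begin{itemize}
\item If $\ca_s$ leaves the interval, then $w(K_{s+1})$ has changed by at least $L^2C/2$ during the stage. By \eqref{eq:geo}, these stages contribute at most $8R\cA/L^2$.
\item If the stage ends with a reset, then $\loss_s>\eta\varphi_s\ge\eta LC/2$. By \eqref{eq:loss} and $\cD\le\cA$, these stages contribute at most $2(2\cA+\cE)/(\eta L)$.
\item Each layer has at most one unfinished stage, and it has $C\le W_{s+1}/L^2$. These contribute at most $2R\cA/L^2$.
\end{itemize}
By \eqref{eq:enrol}, the expected total is at most $100\,\E\cA/(\eta L)$.
\end{proof}

\subsection{Effect of Deletions}\label{sec:del}

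We now show that each insertion causes only constantly many units in expectation.

\begin{lemma}\label{lem:units}
For suitable $\lambda=\poly(\eta)$ and $L=\poly(1/\eta)\log n$, we have $\E\cA=O_\eta(T)$.
\end{lemma}
\begin{proof}
An epoch that ends with a reset has $\eta\mu_s<\loss_s$. In an unfinished epoch all own picks die, so $\mu_s\le\loss_s$. Summing over the epochs and applying \eqref{eq:loss} gives $\eta\cA\le\eta\cA/2+\cD+\delta R\,\cE$, that is,
\begin{equation}\label{eq:main}
\cA\le\frac2\eta\,(\cD+\delta R\,\cE).
\end{equation}

The weight $w(K_{\ell+1}\setminus K_\ell)$ in a call of \proc{Repair}$(\ell)$ leaves $K_{\ell+1}$ in the reset that follows. So \eqref{eq:geo} gives
\[
\sum_{\text{calls}}H/\rho_\ell\le(12/\eta)\cdot2R\cA=192\cA/\eta^2 .
\]
Each call sends at most $\lambda H/\rho_\ell$ elements to the queue. Every other enrolled element remains a guest or resident of its layer until it is deleted or the epoch ends. Hence at most $T+192\lambda\cA/\eta^2$ enrollments are lost.

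We bound $\cD$ by the kind of pick, using parameters $\kappa,\kappa'\in(0,1)$.
\begin{itemize}
\item \emph{Sure picks.} The element remains a resident for the rest of the epoch. So each deletion kills at most one sure pick, and these contribute at most $T$.
\item \emph{Packets.} With probability at most $\kappa$, the chosen member of a packet of size $q$ is among its first $\kappa q$ members in the deletion order. Such picks contribute at most $3\kappa\,\E\cE$ in expectation. If any other packet pick dies, then more than $\kappa q$ enrollments of its packet are lost. These picks contribute at most $3/\kappa$ per lost enrollment.
\item \emph{Tosses.} Apply Lemma~\ref{lem:toss}, noting that $2\le3/\kappa$.
\item \emph{Repairs.} Apply Lemma~\ref{lem:repair}. Over all calls, $\sum|G|\le\cE$ and $\sum Z\le T$.
\end{itemize}
Together with \eqref{eq:enrol}, these bounds give
\[
\E[\cD+\delta R\,\cE]\le\Bigl(1+\frac3\kappa+\frac1{\lambda\kappa'}\Bigr)T+\gamma\,\E\cA,
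\]
where
\[
\gamma=5\delta R+15\kappa+\Bigl(\frac3\kappa+4\Bigr)\frac{192\lambda}{\eta^2}+5\cdot2^{J+2}\kappa'+\frac{200\ln(2n+1)}{\eta L}.
\]
The first term of $\gamma$ is below $\eta/20$. Choose $\kappa$, then $\lambda$ (which fixes $J$), then $\kappa'$, and finally $L$, so that each other term is also at most $\eta/20$. We may take $\kappa,\lambda=\poly(\eta)$ and $\kappa'=\poly(\eta)2^{-J}$. We take $L=\poly(1/\eta)\log n$ large enough also for Lemma~\ref{lem:output} and Theorem~\ref{thm:approx}.

Then $\gamma\le\eta/4$, and \eqref{eq:main} yields $\E\cA\le\E\cA/2+O_\eta(T)$. Since $\E\cA$ is finite, the lemma follows.
\end{proof}

\subsection{Query Time}

The work done on waiting elements is not yet accounted for. For the analysis, give each inserted copy $e$ one \emph{meter} for every layer $h$. While $e$ waits in a list $(s,c)$ with $s\ge h-1$, each pick $p$ appended at a layer $\le h$ adds $w(p)/2^c$ to this meter. Let $\Phi$ be the final sum of all meters.

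\begin{lemma}\label{lem:meter}
$\Phi=O_\eta(\cA\log L)$.
\end{lemma}
\begin{proof}
Just before a pick is appended, consider the sum of $2^{-c}$ over all elements waiting at layer $s$. By (W2), each of them has $2^c\ge\ca_s/4$. If $\ca_s=n\rho_s$, the sum is at most $4/\rho_s$, since at most $n$ elements are active. Otherwise Lemma~\ref{lem:wait} gives
\[
w(K_{s+1})/(4L^2)\le2^c\le w(K_{s+1})/\xi .
\]
So only $O(\log(L/\xi))$ lists at layer $s$ are nonempty, and each contributes at most $2/\rho_s$. A pick $p$ appended at layer $j$ therefore increases $\Phi$ by at most
\[
w(p)\sum_{s\ge j-1}(s-j+2)\,\frac{O(\log(L/\xi))}{\rho_s}=O_\eta(\log L)\,\frac{w(p)}{\rho_j}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:refresh}
The number of calls of \proc{Search} is $O_\eta(T+\cA+\cE)$. Apart from the cost of appending picks, all calls of \proc{Refresh} together make $O_\eta(T+\cE+\cA\log L)$ queries.
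\end{lemma}
\begin{proof}
Each call of \proc{Refresh} follows an increase of more than $\xi$ in a meter since the last test of the element. So there are at most $\Phi/\xi$ such calls.

Say that $e$ \emph{passes} layer $h$ when step 2 of \proc{Refresh} finds that $e$ is not $a_1$-open at $h$. Between two searches for $e$, its layer never increases, so it passes each layer at most once. We claim that if $e$ passes a layer $h<s_0(e)$, then its meter for $h$ has grown by more than $\xi$ since the last search.

At that search, $e$ was $a_2$-open at $s_0(e)$. Hence $f(e\mid K_h)>\max\{R\rho_h,\,a_2\beta_{K_h}(e)\}$. Since then, $e$ has been waiting at layers $\ge h$. Divide this period into intervals at the tests of $e$. If an interval is spent in $(s,c)$, then $f(e\mid K_h)\ge f(e\mid K_s)\ge2^{c-1}$ at its start. So Lemma~\ref{lem:margin} applies with $y_i$ equal to twice the growth of the meter in that interval. If the total growth were at most $\xi$, then $e$ would still be $a_1$-open at $h$. This proves the claim.

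Consequently, the number of passes is at most $\Phi/\xi$ plus the number of searches. Each call of \proc{Refresh} makes $O(1)$ queries, plus $O(1)$ per pass.

It remains to count searches, that is, arrivals in the queue.
\begin{itemize}
\item Insertions account for $T$.
\item Each guest or resident released by \proc{Reset} or \proc{Repair} corresponds to a distinct enrollment or sure pick. Every pick has at least $2\delta$ units, so there are at most $\cE+\cA/(2\delta)$ releases.
\item An element sent to the queue by \proc{Refresh} has passed $d$ layers below $s_0(e)$ since its last search. There are at most $\Phi/(\xi d)=O_\eta(\cA)$ such events.
\item An element removed by (W2) entered its list when $\ca_s<2^{c+1}$. So $w(K_{s+1})$ has since grown by more than $L^22^{c+1}$, and its meter for $s+1$ has grown by more than $L^2$. There are at most $\Phi/L^2=O_\eta(\cA)$ such events.
\item If a reset of layer $\ell$ removes weight $\Delta$, then (W3) releases at most
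\[
\sum_{s\ge\ell-1}\frac{4\cdot2^{s-\ell+2}\Delta}{\xi\rho_s}\le\frac{16R\,\Delta}{\xi\rho_\ell}
\]
elements. By \eqref{eq:geo}, this is $O_\eta(\cA)$ in total.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Theorem~\ref{thm:approx} gives the approximation ratio when $\eta$ is a small enough multiple of $\epsilon$. We add up the queries of one phase.

Each search costs $O(\log\log n)$ queries, and Lemma~\ref{lem:refresh} bounds the number of searches and the cost of refreshes. A pick $p$ appended at layer $j$ affects only the bases indexed by $s\ge j$ and $\tau_s\le x\le w(p)$. There are $O_\eta(\log^2(w(p)/\tau_j))=O_\eta(w(p)/\rho_j)$ of these, so all appending costs $O_\eta(\cA)$.

A trial of \proc{Repair} makes $O(J|G|)$ tests and adds at most $|G|/\lambda$ units to its scratch copy. By Lemma~\ref{lem:repair}, all trials cost $O_\eta(\E\cE)$ in expectation. Finally, there are at most $\cA/(2\delta)$ picks, and each enters and leaves $Y$ at most once. So Lemma~\ref{lem:output} uses $O_\eta(\cA\log L)$ queries.

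By \eqref{eq:enrol} and Lemma~\ref{lem:units}, the expected total is $O_\eta(T\log\log n)$. In the first phase, $T$ is at most the number of updates. Every later phase has $T\le2n$ and is preceded by a phase of $n$ updates.
\end{proof}

\section{Lower Bound}

We prove Theorem~\ref{thm:lower}. The notation of this section is independent of the previous ones, and logarithms are to base $2$.

In the hard instance, each element conflicts with a random lighter element, at one of $D$ weight scales. To make room for it, the algorithm must drop the lighter one. It can afford to do this only if it learns roughly at which scale the conflict lies, and that takes $\Omega(\log D)$ bits.

\subsection{The Instance}

Let $B$ be the largest integer with $n':=(B+1)B^B\le n$, and let $D=\lfloor\sqrt B\rfloor$. Then $\log D=\Theta(\log\log n)$. Take a complete $B$-ary tree of height $B$, whose leaves have height $0$. A node at height $c$ owns $B^c$ elements, each of weight $B^{-c}$. The function $f$ is the total weight. Every height has $B^B$ elements in all.

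Traverse the tree depth first. Insert the elements of a node on entering it, and delete them on leaving it. This takes $2n'$ updates. For a leaf $t$, let $I_t$ be the output just after its element is inserted. At that time exactly one node of each height is active.

Elements at heights above $B-D$ are \emph{roots}. Every other element $y$, owned by a node $v$ at height $c$, independently draws a \emph{parent} $x_y$. To do so, it chooses $j\in\{1,\dots,D\}$ uniformly, and then a uniform element of the ancestor of $v$ at height $c+j$. Denote this distribution by $\nu_v$. The \emph{chain} of $y$ consists of $y$, its parent, and so on up to a root. A set is independent if no two of its elements have the same root. This is a partition matroid.

\begin{lemma}\label{lem:opt}
At every leaf, $\E\,\OPT\ge B-6$.
\end{lemma}
\begin{proof}
Fix an active element $y$ at height $c$ and reveal its chain. Take another active element $y'$ at height $c'\le c$, and reveal its chain until it meets that of $y$. This chain visits each height $i$ at most once, and it then hits the chain of $y$ with probability at most $B^{-i}$. So $y$ and $y'$ have the same root with probability at most $2B^{-\max\{c,c'+1\}}$. The sum over all $y'$ is at most $6/B$.

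The active elements $y$ that share their root with no such $y'$ form an independent set. Its expected weight is at least $(B+1)(1-6/B)\ge B-6$.
\end{proof}

\subsection{Analysis}

Fix an $\alpha$-approximation algorithm with $q$ expected amortized independence queries. Value queries give it no information.

Let $h(x,t)=1$ if $I_t$ meets the chain of $x$, and $h(x,t)=0$ otherwise. For a uniform leaf $t$ and a uniform active element $y$ at height $c$, define $\phi_c=\Pr[y\in I_t]$ and $b_c=\E\,h(y,t)$. By Lemma~\ref{lem:opt},
\begin{equation}\label{eq:value}
\sum_{c=0}^B\phi_c\ge(B-6)/\alpha .
\end{equation}
For a node $v$ and an element $x$ owned by $v$ or an ancestor, let $a_v(x)$ be the average of $h(x,t)$ over the leaves $t$ below $v$. If $v$ has a preceding sibling $v'$ and $x$ is owned by a proper ancestor, put $a^-_v(x)=a_{v'}(x)$ and $d_v(x)=|a_v(x)-a_{v'}(x)|$. For a first child, put $a_v^-=d_v=0$. In both cases $a_v\ge a_v^--d_v$.

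Now let $y$ be a uniformly random non-root element, and let $v$ be its node. Its height is uniform in $\{0,\dots,B-D\}$. The first lemma says that the output has high value only if it often changes at the parent of $y$.

\begin{lemma}\label{lem:change}
$\E\,d_v(x_y)\ge1/\alpha-o(1)$ as $B\to\infty$.
\end{lemma}
\begin{proof}
Since $I_t$ is independent, $h(y,t)=\mathbf 1[y\in I_t]+h(x_y,t)$. Writing $\E_c$ for the expectation given that $y$ has height $c$, we obtain $\phi_c=b_c-\E_c\,a_v(x_y)$.

The function $a_v^-$ is determined by the algorithm's random bits and by the parents of elements inserted before $v$ is entered. So it is independent of $x_y$. The preceding siblings comprise all children except the last, and hence
\[
\E_c\,a^-_v(x_y)\ge\frac1D\sum_{j=1}^Db_{c+j}-\frac1B .
\]
Therefore
\[
\phi_c\le b_c-\frac1D\sum_{j=1}^Db_{c+j}+\frac1B+\E_c\,d_v(x_y).
\]
Sum this over $c\le B-D$. The terms $b_c$ with $D\le c\le B-D$ cancel, so the $b$-terms contribute at most $D$. The heights above $B-D$ add at most $D$ to $\sum_c\phi_c$. Thus $\sum_c\phi_c\le2D+1+B\,\E\,d_v(x_y)$, and \eqref{eq:value} finishes the proof.
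\end{proof}

In contrast, the output rarely changes at a typical element.

\begin{lemma}\label{lem:var}
If $x$ is a fresh sample from $\nu_v$, then $\E\,d_v(x)^2\le2/D$.
\end{lemma}
\begin{proof}
Fix the entire execution, and fix an element $x$ owned by a node at height $i$. Follow a uniformly random path $v_i,v_{i-1},\dots,v_0$ down from that node. The values $a_{v_c}(x)$ form a martingale in $[0,1]$, so
\[
\sum_{c<i}\E\bigl(a_{v_c}(x)-a_{v_{c+1}}(x)\bigr)^2\le\frac14 .
\]
Comparing two consecutive siblings through their common parent node shows that $\E\,d_{v_c}(x)^2$ is at most four times the $c$th term. Hence $\sum_{c<i}\E\,d_{v_c}(x)^2\le1$.

In the experiment of the lemma, each pair of heights $(c,i)$ has probability at most $1/(D(B-D+1))$. Summing over the $B$ possible values of $i$ gives $\E\,d_v(x)^2\le B/(D(B-D+1))\le2/D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
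Let $\zeta=D^{-1/4}$, and define $P=\Pr[d_v(x_y)>\zeta]$ and $Q=\Pr[d_v(x)>\zeta]$, with $x$ as in Lemma~\ref{lem:var}. Lemmas~\ref{lem:change} and~\ref{lem:var} give $P\ge1/\alpha-o(1)$ and $Q\le2/\sqrt D$.

Let $\Pi$ consist of the algorithm's random bits and the answers to all its independence queries. Given the random bits, the possible answer strings form a prefix-free binary code, and their expected length is at most $2qn'$. So the mutual information between $\Pi$ and the collection of all parents is at most $2qn'$.

Let $V_y$ be the list of parents of the elements inserted before $y$. The parents are independent, so the chain rule gives
\[
\sum_yI(x_y;\Pi,V_y)=\sum_yI(x_y;\Pi\mid V_y)\le2qn'.
\]
There are at least $n'/2$ non-root elements, so the average term is at most $4q$.

The function $d_v$ is determined by $y$, $\Pi$ and $V_y$. Moreover, $I(x_y;\Pi,V_y)$ is the relative entropy between the law of $(x_y,\Pi,V_y)$ and the law obtained by replacing $x_y$ with a fresh sample. By convexity and data processing, the binary relative entropy of $P$ with respect to $Q$ is at most $4q$. Therefore
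\[
4q\ge P\log(1/Q)-1\ge\bigl(1/\alpha-o(1)\bigr)\log(\sqrt D/2)-1 ,
\]
which gives $q=\Omega(\alpha^{-1}\log\log n)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ICML} K.~Banihashem, L.~Biabani, S.~Goudarzi, M.~Hajiaghayi, P.~Jabbarzade, and M.~Monemizadeh. Dynamic constrained submodular optimization with polylogarithmic update time. \emph{ICML}, 2023.
\bibitem{SODA} K.~Banihashem, L.~Biabani, S.~Goudarzi, M.~Hajiaghayi, P.~Jabbarzade, and M.~Monemizadeh. Dynamic algorithms for matroid submodular maximization. \emph{SODA}, 2024.
\bibitem{BGHJM} K.~Banihashem, S.~Goudarzi, M.~Hajiaghayi, P.~Jabbarzade, and M.~Monemizadeh. From linear to polylogarithmic: Dynamic submodular maximization over matroids. arXiv:2610.35131, 2026.
\bibitem{BGS} S.~Baswana, M.~Gupta, and S.~Sen. Fully dynamic maximal matching in $O(\log n)$ update time. \emph{FOCS}, 2011.
\bibitem{CK} A.~Chakrabarti and S.~Kale. Submodular maximization meets streaming: Matchings, matroids, and more. \emph{Mathematical Programming}, 2015.
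\bibitem{CP} X.~Chen and B.~Peng. On the complexity of dynamic submodular maximization. \emph{STOC}, 2022.
\bibitem{dVG} T.~de Vos and M.~Grilnberger. Dynamic matroids: Base packing and covering. arXiv:2511.15460, 2025.
\bibitem{Dru} A.~Drucker. High-confidence predictions under adversarial uncertainty. \emph{ITCS}, 2012.
\bibitem{Cons} P.~D\"utting, F.~Fusco, S.~Lattanzi, A.~Norouzi-Fard, O.~Svensson, and M.~Zadimoghaddam. A general framework for dynamic consistent submodular maximization. arXiv:2606.04946, 2026.
\bibitem{DFLNZ} P.~D\"utting, F.~Fusco, S.~Lattanzi, A.~Norouzi-Fard, and M.~Zadimoghaddam. Fully dynamic submodular maximization over matroids. \emph{ACM Transactions on Algorithms}, 2025.
\bibitem{FLNSZ} M.~Feldman, P.~Liu, A.~Norouzi-Fard, O.~Svensson, and R.~Zenklusen. Streaming submodular maximization under matroid constraints. \emph{ICALP}, 2022.
\bibitem{GKKP} A.~Gupta, R.~Krishnaswamy, A.~Kumar, and D.~Panigrahi. Online and dynamic algorithms for set cover. \emph{STOC}, 2017.
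\bibitem{HMM} M.~Hajiaghayi, D.~Mittal, and M.~Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684, 2026.
\bibitem{LMNTZ} S.~Lattanzi, S.~Mitrovi\'c, A.~Norouzi-Fard, J.~Tarnawski, and M.~Zadimoghaddam. Fully dynamic algorithm for constrained submodular optimization. \emph{NeurIPS}, 2020.
\bibitem{Mey} A.~Meyerson. Online facility location. \emph{FOCS}, 2001.
\bibitem{Mon} M.~Monemizadeh. Dynamic submodular maximization. \emph{NeurIPS}, 2020.
\bibitem{PD} M.~P\u{a}tra\c{s}cu and E.~D.~Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM Journal on Computing}, 2006.
\bibitem{Sol} S.~Solomon. Fully dynamic maximal matching in constant update time. \emph{FOCS}, 2016.
\bibitem{ZTG} G.~Zhang, N.~Tatti, and A.~Gionis. Coresets remembered and items forgotten: Submodular maximization with deletions. \emph{ICDM}, 2022.
\end{thebibliography}

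\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:output}]
All weights in this proof are rounded weights. Let $Y_c$ be the set of picks in $Y$ of weight $x_c=(1+\eta)^c$.

\emph{Merging one class.}
Let $I$ be an independent set of picks lighter than $x$, and let $C$ be an independent set of $r$ picks of weight $x$. We define $\proc{Merge}(I,C)$. If $rx\le\hw(I)/L$, it \emph{skips} $C$ and returns $I$.

Otherwise sort $I$ by decreasing weight and cut it into consecutive blocks. A pick of weight at least $\eta x$ forms a block by itself. Lighter picks are grouped into blocks of weight in $[\eta x,2\eta x)$, except that the last block may be lighter. There are $b\le rL/\eta+1$ blocks. Starting from $C$, scan the blocks and accept each one that keeps the set independent.

Each rejected block increases the nullity of the union of $C$ and the blocks scanned so far. The nullity of $C\cup I$ is at most $r$, so at most $r$ blocks are rejected. On $C$ and on the picks of weight at least $\eta x$, the scan agrees with the greedy algorithm. Among the lighter picks, it rejects weight at most $2\eta xr$. So the result has weight at least $\wrk(I\cup C)-2\eta\,\hw(C)$.

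To perform the scan, use binary search to find the first rejected block among the next $\lceil b/r\rceil$ blocks. Each such search rejects a block or accepts all of these blocks. So $O(r)$ searches suffice, and they use $O(r\log L)$ queries in total.

\emph{The data structure.}
For each $c$, store a set $X_c$ and an independent set $I_c\subseteq X_c$, both initially empty. To \emph{rebuild} class $c$, set $X_c\gets X_{c-1}\cup Y_c$ and $I_c\gets\proc{Merge}(I_{c-1},Y_c)$. Let $m_c$ be the weight of $Y_c$ at its last rebuild. Let $d_c$ be the total weight of the changes to $X_{c-1}$ and $Y_c$ since then. After $Y$ changes, go through the classes in increasing order and rebuild those with $d_c>\eta m_c$. All sufficiently high classes are empty and copy the pair below them; call this pair $(X,I^*)$. The output is $I^*\cap Y$.

\emph{Cost.}
A rebuild changes $X_c$ by weight at most $d_c$. By induction, the total change of $X_c$ is at most the total weight of the changes to $Y_{c'}$ over all $c'\le c$. At a rebuild we have $|Y_c|x_c\le m_c+d_c\le2d_c/\eta$. So one change in class $c'$ is charged at most $(2/\eta)\sum_{c\ge c'}x_{c'}/x_c=O(\eta^{-2})$ merged picks, and each merged pick costs $O(\log L)$ queries.

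\emph{Quality.}
The set $I^*$ was produced by a chain of merges, one for each weight class of $X$. If $I\subseteq X'$, then submodularity gives $\wrk(X'\cup C)-\wrk(I\cup C)\le\wrk(X')-\wrk(I)$. Hence $\wrk(X)-\hw(I^*)$ is at most the sum of the losses of these merges.

Let $V=\hw(X)$. Merges that do not skip lose at most $2\eta V$ in total. A skipped class $c$ loses at most $\min\{nx_c,V/L\}$, and it is empty if $x_c>V$. The classes with $x_c\le\eta^2V/n$ thus lose at most $2\eta V$. By the assumption on $L$, the remaining skipped classes lose at most $\eta V$. Therefore $\hw(I^*)\ge\wrk(X)-5\eta V$.

Finally, $\sum_cd_c\le\eta\sum_cm_c\le\eta(\hw(Y)+\sum_cd_c)$. So $\hw(X\triangle Y)\le\sum_cd_c\le2\eta\,\hw(Y)$, and in particular $V\le(1+2\eta)\hw(Y)$. It follows that
\[
\hw(I^*\cap Y)\ge\wrk(Y)-\hw(X\triangle Y)-5\eta V\ge\wrk(Y)-8\eta\,\hw(Y).\qedhere
\]
\end{proof}

\end{document}
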